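\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
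\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Homological stability with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a general stability theorem for the cohomology of families of groups with coefficients in arbitrary finite dimensional representations, over arbitrary fields. In each degree, the cohomology of the $n$th group with coefficients in $M$ is the untwisted cohomology tensored with the invariants of $M$, up to an error of dimension $O(\dim M/n)$. This order of magnitude is optimal. The theorem covers mapping class groups, automorphism groups of free groups, integral linear and symplectic groups and, after passing to commutator subgroups, braid groups. We apply it to estimate the cohomology of every local system on the moduli space of curves, to bound the homology of every finite index subgroup, and to bound the dimensions of character varieties.
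\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Twisted coefficients}

Let $\Gamma_1\subset \Gamma_2\subset\cdots$ be one of the classical families of groups with homological stability, such as the mapping class groups $\Mod_{g,1}$, the groups $\Aut(F_n)$, or the braid groups. The stability theorems for these groups extend to certain twisted coefficients. Dwyer \cite{Dw} and van der Kallen \cite{vdK} did this for general linear groups, Ivanov \cite{Iv} for mapping class groups, and Randal-Williams--Wahl \cite{RWW} in general. All of these results concern compatible sequences of representations which are \emph{polynomial}, and their stable ranges depend on the polynomial degree. Miller--Patzt--Petersen--Randal-Williams \cite{MPPRW} removed this dependence for coefficients pulled back from irreducible algebraic representations of suitable arithmetic quotients.

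Most representations are not of this kind. Permutation modules of finite covers, quantum representations, and their reductions modulo primes are typical examples. For such coefficients stability in the usual sense can fail already in degree zero, even when the ranks grow polynomially; see Hoang--Souli\'e \cite{HS}. One can nevertheless ask how large the cohomology of an arbitrary representation $M$ can be. Counting cells in a classifying space bounds $\dim H^k(\Gamma_n;M)/\dim M$, but for the standard classifying spaces this bound grows with $n$. We are led to two questions.
\begin{enumerate}
\item For fixed $k$, is $\dim H^k(\Gamma_n;M)/\dim M$ bounded independently of $n$ and $M$?
\item If so, what is its asymptotic behavior as $n\to\infty$?
\end{enumerate}

For finite simple groups and $k=2$, the analogue of the first question is a conjecture of Holt \cite{Ho}. It was proved by Guralnick--Kantor--Kassabov--Lubotzky \cite{GKKL1}, who also raised the problem of higher degrees. Their bounded presentations \cite{GKKL2} settle the case $k=2$ for $\SL_n(\Z)$. We are not aware of an earlier answer, for any of the three families above, to the first question when $k\ge3$ or to the second when $k\geq 1$. The purpose of this paper is to answer both questions in every degree.

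\subsection{Stability up to a small error}

We work with families $\G=\{\Gamma_n\}_n$ which form a braided monoidal groupoid, and we write $G_n=[\Gamma_n,\Gamma_n]$. We call $\G$ \emph{admissible} if the usual complexes of homological stability are increasingly acyclic, the abelianizations stabilize, and $G_n$ is perfect and of type $\FP_\infty$ for large $n$. See Definition \ref{admissible} for the precise conditions. The groups $G_n$ that arise this way include
\[ \Mod_{n,1},\qquad \SAut(F_n),\qquad \SL_n(\Z),\qquad \Sp_{2n}(\Z),\qquad [\Br_n,\Br_n].\]
All modules in this paper are finite dimensional over a field $\F$. For a $G_n$-module $M$ and $m\le n$, let $\tau_m(M)$ be the multiplicity of the trivial module in a composition series of the restriction of $M$ to $G_m$. In particular $\tau_m(M)\le\dim M$. Our main theorem is the following.

\begin{atheorem}\label{main}
Let $\G$ be admissible and let $k\ge0$. There are constants $C$ and $N$ with the following property. For every $n\ge N$, every field $\F$, and every $\F G_n$-module $M$, the kernel and the cokernel of the natural map
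\[ H^k(G_n;\F)\otimes M^{G_n}\longrightarrow H^k(G_n;M)\]
have dimension at most
\[ C\,\frac{\tau_m(M)}{n}\ \le\ C\,\frac{\dim M}{n},\qquad\text{where } m=\lceil n/5^k\rceil .\]
\end{atheorem}

Thus $\dim H^k(G_n;M)\le C\dim M/n$ for every nontrivial irreducible module $M$. The map is an isomorphism as soon as $\tau_m(M)<n/C$, however large $M$ may be. Corollary \ref{gamma} gives the corresponding statement for the groups $\Gamma_n$.

\begin{remark}
The factor $1/n$ cannot be improved. The first rational homology of the surface is a $\Mod_{g,1}$-module of dimension $2g$ without invariants, and its stable cohomology is nonzero in every odd degree (see Kawazumi \cite{Ka}).
\end{remark}

\subsection{Bounded variation}

Classical stability says that the relative groups $H^k(G_i,G_{i-1};\F)$ vanish for all large $i$. With coefficients in an arbitrary module this is false. We show that it remains true in an averaged sense.

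\begin{atheorem}\label{variation}
Let $\G$ be admissible and let $k\ge0$. There are integers $w$ and $B$ such that for every $n\geq w$, every field $\F$, and every $\F G_n$-module $M$,
\[ \sum_{w<i\le n}\ \sum_{q\le k}\dim H^q(G_i,G_{i-1};M)\le B\dim M .\]
\end{atheorem}

Both theorems follow from a single inequality, Proposition \ref{key}. It bounds the sum of the kernels of \emph{all} restriction maps in degree $k$ between $G_n$ and $G_a$ by the cokernel of \emph{one} restriction map in a lower degree.

The proof uses two known techniques. The first is to control the two leftmost columns of Quillen's spectral sequence by the lower rows, and then to control the remaining columns by those two. This is standard in representation stability; see Putman--Sam \cite{PS} and Church--Miller--Nagpal--Reinhold \cite{CMNR}. The second is to compare a coefficient system with its shift and to pass to the cokernel. This goes back to Dwyer \cite{Dw} and underlies the regularity theorem of Church--Ellenberg \cite{CE}. In the braided setting, Miller--Patzt--Petersen \cite[Section 3.1]{MPP} use it to prove that the central stability homology of a polynomial coefficient system vanishes in a range. In those arguments the iterated cokernels eventually vanish, and for our modules they need not. We stop after two steps. The dimension of the second cokernel is essentially a second difference, so its sum over all ranks telescopes.

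\subsection{Applications}

We give three consequences of Theorem \ref{main}.

\vspace{.1in}
\noindent\textbf{Local systems on the moduli space of curves:}

\noindent Let $\cM_g$ be the moduli stack of smooth complex curves of genus $g$. Its rational cohomology in low degrees is known by the theorems of Harer \cite{Ha} and Madsen--Weiss \cite{MW}. For a local system $V$ on $\cM_g$, let $u(V)\le\operatorname{rank}V$ be the dimension of the generalized $1$-eigenspace of a Dehn twist about a nonseparating curve.

\begin{theorem}\label{moduli}
For every $k$ there is a constant $C$ such that the following holds for all large $g$. If $V$ is a local system on $\cM_g$ over a field $\F$ in which $2g-2\neq0$, then the kernel and cokernel of
\[H^k(\cM_g;\F)\otimes H^0(\cM_g;V)\longrightarrow H^k(\cM_g;V)\]
have dimension at most $C\,u(V)/g$.
\end{theorem}

For instance, if Dehn twists do not have the eigenvalue $1$, then $H^k(\cM_g;V)=0$ in a range which does not depend on $V$.

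\vspace{.1in}
\noindent\textbf{Finite index subgroups:}

\noindent Putman \cite{Pu} proved that the level $\ell$ subgroups of mapping class groups have the same rational cohomology as the full group in a stable range. We prove an approximate version for all subgroups of finite index and all fields.

\begin{theorem}\label{covers}
Let $\G$ be admissible and let $k\ge0$. There is a constant $C$ such that for all large $n$, all subgroups $H\subseteq G_n$ of finite index, and all fields $\F$, the kernel and cokernel of $H^k(G_n;\F)\to H^k(H;\F)$ have dimension at most $C\,[G_n:H]/n$. Moreover, $H_k(H;\Z)$ is generated by at most $C+C\,[G_n:H]/n$ elements.
\end{theorem}

For fixed $n$, Abert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG} proved that the homology of $\SL_n(\Z)$ and of mapping class groups grows sublinearly in low degrees along Farber sequences of subgroups. Along such sequences their conclusion is stronger than ours. Theorem \ref{covers} instead makes no assumption on $H$.

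\vspace{.1in}
\noindent\textbf{Character varieties:}

\noindent A two-generator presentation bounds the dimension of the variety of irreducible $d$-dimensional representations by $d^2+1$. We gain a factor of $n$.

\begin{theorem}\label{characters}
Let $\Gamma_n$ be $\Br_n$, $\Mod_{n,1}$, or $\Aut(F_n)$. There is a constant $C$ such that for all large $n$ and all $d$, the variety of conjugacy classes of irreducible representations $\Gamma_n\to\GL_d(\mathbb C)$ has dimension at most $1+Cd^2/n$.
\end{theorem}

\subsection{Outline of the paper}

Section \ref{prelim} fixes the setting and records two lemmas on composition factors. In Section \ref{rows}, we estimate the rows of Quillen's spectral sequence and prove the main inequality. In Section \ref{stability}, we deduce Theorem \ref{variation} and then Theorem \ref{main}. The applications are proved in Section \ref{applications}.

\section{Groupoids, complexes, and composition factors}\label{prelim}

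\subsection{Admissible groupoids}

Throughout, $\G$ is a strict braided monoidal groupoid. Its objects are the natural numbers, the monoidal product is addition, and the only morphisms are the automorphism groups $\Gamma_n$. We assume that $\Gamma_0$ is trivial and that the maps $\oplus\colon\Gamma_a\times\Gamma_b\to\Gamma_{a+b}$ are injective.

For an interval $I\subseteq[1,n]$ of integers, we write $\Gamma_I\subseteq\Gamma_n$ for the copy of $\Gamma_{|I|}$ placed in the positions $I$, and $G_I$ for its commutator subgroup. Disjoint intervals give commuting subgroups. The braiding defines a homomorphism $\Br_n\to\Gamma_n$. We write $s_1,\dots,s_{n-1}$ both for the standard generators of $\Br_n$ and for their images. For $i\le n$, we regard $G_i$ as the subgroup $G_{[n-i+1,n]}$ of $G_n$.

For $0\le p\le n$, let
\[X_p=\Gamma_n/\Gamma_{[p+1,n]}.\]
This is a left $\Gamma_n$-set with a commuting right action of $\Gamma_{[1,p]}$, and hence of $\Br_p$. For $1\le i\le p+1$, let $\partial_i\colon X_{p+1}\to X_p$ be right multiplication by $s_is_{i+1}\cdots s_p$ followed by the projection. In particular, $\partial_{p+1}$ is the projection.

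\begin{definition}
Let $W_n$ be the semisimplicial set whose set of $l$-simplices is $X_{l+1}$, with face maps $\partial_1,\dots,\partial_{l+1}$.
\end{definition}

The simplicial identities follow from the braid relations, by the computation in \eqref{cosimplicial} below. Conjugation by the half twist identifies $W_n$ with the semisimplicial set of Randal-Williams--Wahl \cite[Definition 2.1]{RWW}, up to the order of the vertices and up to replacing the braiding by its inverse.

\begin{definition}\label{admissible}
We say that $\G$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item For every $k$, we have $\widetilde H_l(W_n;\Z)=0$ for all $l\le k$ once $n$ is large enough.
\item There is $n_0\geq 1$ such that for all $n\ge n_0$, the group $\Gamma_n$ is finitely generated, the map $\Gamma_n^{\ab}\to\Gamma_{n+1}^{\ab}$ is an isomorphism, and $G_n$ is perfect and of type $\FP_\infty$.
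\end{enumerate}
\end{definition}

\begin{proposition}\label{examples}
The families $\Mod_{n,1}$, $\Aut(F_n)$, $\GL_n(\Z)$, $\Sp_{2n}(\Z)$, and $\Br_n$ are admissible.
\end{proposition}

\begin{proof}
For the braided monoidal structures and for condition (1), see \cite[Section 5]{RWW}. In each case the connectivity of $W_n$ grows linearly with $n$.

For $n\ge5$, the abelianizations are $0$, $\Z/2$, $\Z/2$, $0$, and $\Z$ respectively, and the commutator subgroups are perfect. This is classical for the matrix groups. For the others see \cite[Chapter 5]{FM}, Gersten \cite{Ge}, and Gorin--Lin \cite{GL}. All five groups are of type $\FP_\infty$, since each has a finite index subgroup with a finite classifying space; see \cite{Ha2,CV,BS}. This passes to subgroups of finite index. Finally, the direct product of $[\Br_n,\Br_n]$ with the center of $\Br_n$ has finite index in $\Br_n$. Hence $[\Br_n,\Br_n]$ is a retract of a group of type $\FP_\infty$, and so is of type $\FP_\infty$.
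\end{proof}

From now on $\G$ is admissible.

\begin{lemma}\label{blocks}
Let $I\subseteq[1,n]$ be an interval with $|I|\ge n_0$.
\begin{enumerate}
\item We have $G_n\cap\Gamma_I=G_I$ and $G_n\Gamma_I=\Gamma_n$.
\item Cut $[1,n]$ into intervals, one of which is $I$, and rearrange them in any order. There is an element of $G_n$ which, for each of these intervals $J$, conjugates $G_J$ onto the group of the interval to which $J$ has been moved.
\end{enumerate}
\end{lemma}

\begin{proof}
By naturality of the braiding, a cabled braid $\beta\in\Gamma_n$ inducing the given rearrangement has the conjugation property in (2). In particular, all inclusions of intervals of a given length are conjugate in $\Gamma_n$. So $\Gamma_I^{\ab}\to\Gamma_n^{\ab}$ is an isomorphism, which gives (1). By (1) there is $\gamma\in\Gamma_I$ with $\beta\gamma\in G_n$. Since $\gamma$ normalizes each $G_J$, the element $\beta\gamma$ proves (2).
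\end{proof}

\subsection{Composition factors}

For a group $O$ and an $O$-module $M$, let $\tau_O(M)$ be the multiplicity of the trivial module as a composition factor. This function is additive in short exact sequences. By Lemma \ref{blocks}, $\tau_m(M)=\tau_{G_I}(M)$ for every interval $I$ of length $m\geq n_0$. It is nonincreasing in $m$.

\begin{lemma}\label{counting}
Let $m,b\ge n_0$ and $m\le u\le n-b$. Let $O=G_{[1,u]}$, and let $M$ be a $G_n$-module. Let $\mu$ be the sum of the dimensions of those composition factors of $M$, as a module over $O\times G_b$, on which $O$ acts trivially and $G_b$ does not. Then
\[\mu\le\frac{b}{u-m+1}\,\tau_m(M).\]
\end{lemma}

\begin{proof}
Let $t=\lfloor(u-m)/b\rfloor$. Choose disjoint intervals $J_1,\dots,J_t\subseteq[m+1,u]$ of length $b$, and put $J_0=[n-b+1,n]$. Restrict $M$ to
\[G_{[1,m]}\times G_{J_0}\times\dots\times G_{J_t}.\]
Let $\mu_l$ be the sum of the dimensions of the composition factors on which $G_{J_l}$ acts nontrivially and the other direct factors act trivially. A composition factor counted by $\mu$ is an irreducible $G_{J_0}$-module, so $\mu\le\mu_0$. Exchanging $J_0$ and $J_l$ by Lemma \ref{blocks} shows that $\mu_l=\mu_0$. No composition factor is counted twice, and all are trivial on $G_{[1,m]}$. Hence $(t+1)\mu\le\tau_m(M)$, and $t+1\geq(u-m+1)/b$.
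\end{proof}

\begin{lemma}\label{trivial}
Let $O$ be a finitely generated perfect group and let $M$ be an $O$-module. Then
\[\tau_O(M)\le\dim M^O+\sum_V\dim H^1(O;V),\]
where $V$ runs over the nontrivial composition factors of $M$, with multiplicity.
\end{lemma}

\begin{proof}
Let $\chi(M)=\dim H^0(O;M)-\dim H^1(O;M)$. The first six terms of the long exact sequence show that $\chi(M)\ge\chi(M')+\chi(M/M')$ for every submodule $M'$. Also $\chi(\F)=1$, because $O$ is perfect. So
\[\dim M^O\ge\chi(M)\ge\tau_O(M)-\sum_V\dim H^1(O;V).\qedhere\]
\end{proof}

\section{The rows of the spectral sequence}\label{rows}

In this section, we fix an auxiliary group $O$. We also fix a nonnegative function $\lambda$ on $O$-modules which is additive in short exact sequences. We will later take $\lambda=\dim$ or $\lambda=\tau_O$. All vector spaces in this section are $O$-modules, and all maps are $O$-equivariant.

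\subsection{Braided modules}

\begin{definition}
A \emph{braided module} $N$ is a sequence of $\Br_p$-modules $N_p$, for $p\ge0$, with $\Br_p$-equivariant maps $\rho\colon N_p\to N_{p+1}$ such that $s_{p+1}\rho^2=\rho^2$ on $N_p$.
\end{definition}

These are the coefficient systems for braid groups of \cite{RWW}. They form an abelian category. For $1\le i\le p+1$, put
\[\delta_i=s_is_{i+1}\cdots s_p\,\rho\colon N_p\longrightarrow N_{p+1}.\]
For $i<j$, the braid relations give the following identity of maps $N_p\to N_{p+2}$:
\begin{equation}\label{cosimplicial}
\delta_i\delta_{j-1}=(s_i\cdots s_{p+1})(s_{j-1}\cdots s_p)\rho^2=(s_j\cdots s_{p+1})(s_i\cdots s_{p+1})\rho^2=\delta_j\delta_i .
\end{equation}
Hence for every $p$ there is a cochain complex $C_p(N)$ with
\[C_p^j(N)=N_{p+j},\qquad d_p=\sum_{i=p+1}^{p+j+1}(-1)^{i-p-1}\delta_i\qquad(j\ge0).\]
The functor $C_p$ is exact.

The \emph{shift} $\Sigma N$ is given by $(\Sigma N)_p=N_{p+1}$. It has the same maps $\rho$, and $s_i\in \Br_p$ acts on it as $s_{i+1}$. Thus $C_p(\Sigma N)=C_{p+1}(N)$. The maps $\delta_1$ form a morphism $N\to\Sigma N$. Indeed, they are equivariant since $(s_1\cdots s_p)s_l=s_{l+1}(s_1\cdots s_p)$ for $l<p$, and they commute with $\rho$ since $s_{p+1}\rho^2=\rho^2$. Let $KN$ be the kernel of this morphism and $\Delta N$ its cokernel. As $\delta_1$ differs from $\rho$ by an automorphism of the target,
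\[(KN)_p=\ker(\rho\colon N_p\to N_{p+1})=H^0(C_p(N)),\]
and $(\Delta N)_p$ is isomorphic to the cokernel of $\rho\colon N_p\to N_{p+1}$.

\begin{lemma}\label{null}
The map $\delta_1\colon C_p(N)\to C_p(\Sigma N)$ is zero on cohomology.
\end{lemma}

\begin{proof}
Let $x\in N_{p+j}$ be a cocycle of $C_p(N)$. If $j=0$, then $\delta_{p+1}x=d_px=0$. If $j\ge1$, we may view $x$ as an element of $C_{p+1}^{j-1}(N)$, and $0=d_px=\delta_{p+1}x-d_{p+1}x$. In both cases $\delta_{p+1}x$ is a coboundary in $C_{p+1}(N)$. The braid $\beta=s_1\cdots s_p$ commutes with $\delta_i$ for $i\ge p+2$, so it is an automorphism of $C_{p+1}(N)$. Therefore $\delta_1x=\beta\delta_{p+1}x$ is a coboundary too.
\end{proof}

\begin{definition}
For a braided module $N$, put
\begin{gather*}
h^j_p(N)=\lambda\big(H^j(C_p(N))\big),\qquad t_p(N)=\lambda\big((KN)_p\big),\qquad t'_p(N)=\lambda\big((K\Delta N)_p\big),\\
e_p(N)=\lambda\big((\Delta N)_p\big),\qquad c_p(N)=\lambda\big((\Delta\Delta N)_p\big).
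\end{gather*}
\end{definition}

The next lemma says that $h^0$, $h^1$, and the second difference $c$ control everything else.

\begin{lemma}\label{estimates}
Every braided module satisfies the following.
\begin{enumerate}
\item $c_p=e_{p+1}-e_p+t'_p$.
\item $t_p+t'_p\le h^0_p+h^0_{p+1}+h^0_{p+2}+h^1_p$.
\item $h^j_p\le t_{p+j}+t'_{p+j-1}+c_{p+j-2}$ for $j\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the exact sequence
\[0\to(K\Delta N)_p\to(\Delta N)_p\to(\Delta N)_{p+1}\to(\Delta\Delta N)_p\to0.\]

Let $N'=N/KN$. We use the long exact sequences obtained by applying $C_p$ to
\[0\to KN\to N\to N'\to0\qquad\text{and}\qquad0\to N'\to\Sigma N\to\Delta N\to0.\]
The second gives $t'_p=h^0_p(\Delta N)\le h^0_{p+1}(N)+h^1_p(N')$. The first gives $h^1_p(N')\le h^1_p(N)+h^2_p(KN)$. Since $h^2_p(KN)\le t_{p+2}$ and $t_p=h^0_p$, this proves (2).

Now let $j\ge1$. By Lemma \ref{null}, the composite
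\[H^j(C_p(N))\longrightarrow H^j(C_p(N'))\longrightarrow H^j(C_p(\Sigma N))\]
vanishes. The kernel of the first map is a subquotient of $(KN)_{p+j}$. The kernel of the second is a quotient of $H^{j-1}(C_p(\Delta N))$. Hence
\[h^j_p(N)\le t_{p+j}(N)+h^{j-1}_p(\Delta N).\]
For $j\geq2$, apply this inequality to $N$ and then to $\Delta N$. Since $h^{j-2}_p(\Delta\Delta N)\le c_{p+j-2}(N)$, we obtain (3).
\end{proof}

\subsection{Quillen's spectral sequence}

Let $M$ be a $(G_n\times O)$-module. For $p\le n-n_0$, put
\[N^q_p=H^q\big(G_n;\Map(X_p,M)\big),\]
and put $N^q_p=0$ for $p>n-n_0$. The right actions of the braid groups on the sets $X_p$ and the projections $X_{p+1}\to X_p$ make $N^q$ a braided module, with $\delta_i=\partial_i^*$. Here the condition $s_{p+1}\rho^2=\rho^2$ holds because $s_{p+1}\in\Gamma_{[p+1,n]}$.

By Lemma \ref{blocks}, $X_p=G_n/G_{n-p}$ for $p\le n-n_0$. Shapiro's lemma therefore identifies
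\[N^q_p=H^q(G_{n-p};M),\]
and it identifies $\rho$ with restriction. In particular $N^q_p$ is finite dimensional.

Fix $k$. Choose $n_1\ge n_0$ such that $\widetilde H_l(W_i;\Z)=0$ for all $l\le k$ and all $i\ge n_1$.

\begin{lemma}\label{quillen}
If $q\le k$ and $p\le n-n_1-k-3$, then
\[h^0_p(N^q)+h^1_p(N^q)\le\sum_{0\le q'<q}\Big(h_p^{q-q'+1}(N^{q'})+h_p^{q-q'+2}(N^{q'})\Big).\]
\end{lemma}

\begin{proof}
Induce the augmented chain complex of $W_{n-p}$ from $\Gamma_{[p+1,n]}$ to $\Gamma_n$. The result is a complex
\[\Z X_p\longleftarrow\Z X_{p+1}\longleftarrow\Z X_{p+2}\longleftarrow\cdots\]
of free abelian groups, whose differentials are the alternating sums of the maps $\partial_i$ with $i>p$. It is exact at $\Z X_{p+j}$ for $j\le k+1$. So the cochain complex $\Map(X_{p+*},M)$ is exact in degrees $\le k+1$.

Consequently the hypercohomology spectral sequence
\[E_1^{j,q}=H^q\big(G_n;\Map(X_{p+j},M)\big)\]
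converges to zero in total degrees $\le k+1$. For $j\le k+2$, we have $E_2^{j,q}=H^j(C_p(N^q))$. From the second page on, no differential enters the columns $j=0,1$. For $q\leq k$, the groups $E_2^{0,q}$ and $E_2^{1,q}$ are therefore filtered by subquotients of the groups $E_2^{r,q-r+1}$ and $E_2^{r+1,q-r+1}$ respectively, with $2\le r\le q+1$.
\end{proof}

\subsection{The main inequality}

For $n_0<i\le n$, let $t^q(i)$ and $e^q(i)$ be the values of $\lambda$ on the kernel and on the cokernel of the restriction map
\[H^q(G_i;M)\longrightarrow H^q(G_{i-1};M).\]
Thus $t^q(i)=t_{n-i}(N^q)$ and $e^q(i)=e_{n-i}(N^q)$. Put
\begin{equation}\label{constants}
L=k+4,\qquad c=kL+1,\qquad w=n_1+c+k+4 .
\end{equation}
These numbers depend only on $k$ and $\G$.

\begin{proposition}\label{key}
Let $M$ be a $(G_n\times O)$-module.
\begin{enumerate}
\item If $w\le a\le n$, then
\[\sum_{a<i\le n}t^k(i)\ \le\ 13^k\max\{\,e^q(i)\mid 0\le q<k,\ a-c<i\le a\,\},\]
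where the maximum of the empty set is $0$.
\item If $w<i\le n$, then $e^0(i)\le e^0(i-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $q\le k$ and $P\geq0$, define
\[S^q(P)=\sum_{p=0}^P\big(t_p(N^q)+t'_p(N^q)\big),\qquad F^q(P)=S^q(P)+\sum_{p=0}^Pc_p(N^q).\]
Summing Lemma \ref{estimates}(1) over $p$, the differences telescope, and we get
\begin{equation}\label{telescope}
F^q(P)\le e_{P+1}(N^q)+2S^q(P).
\end{equation}
By Lemma \ref{estimates}(3), we have $\sum_{p\le P}h^j_p(N^q)\le F^q(P+k+2)$ whenever $2\le j\le k+2$. Combining this with Lemma \ref{estimates}(2) and Lemma \ref{quillen} gives
\begin{equation}\label{recursion}
S^q(P)\le3\sum_{p=0}^{P+2}\big(h^0_p(N^q)+h^1_p(N^q)\big)\le6\sum_{q'<q}F^{q'}(P+L),
\end{equation}
provided that $P\le n-n_1-k-5$.

We prove (1). We may assume that $a<n$. Let $P=n-a-1$, and let $E$ be the maximum in the statement. Then $e_p(N^q)\le E$ for $q<k$ and $P<p\le P+kL+1$. Since $a\ge w$, we have $P+kL\le n-n_1-k-5$, so \eqref{recursion} applies to all arguments up to $P+kL$. We claim that
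\[F^q(P+lL)\le13^qE\qquad\text{for }q<k\text{ and }1\le l\le k-q.\]
Indeed, by \eqref{telescope}, \eqref{recursion}, and induction on $q$,
\[F^q(P+lL)\le E+12\sum_{q'<q}F^{q'}\big(P+(l+1)L\big)\le E+12\sum_{q'<q}13^{q'}E=13^qE.\]
One more application of \eqref{recursion} yields
\[\sum_{a<i\le n}t^k(i)\le S^k(P)\le6\sum_{q<k}13^qE\le13^kE.\]

For (2), take $q=0$ in \eqref{recursion}. It shows that $t'_p(N^0)=0$ for $p\le n-w$. By Lemma \ref{estimates}(1), we get $e_{p+1}(N^0)-e_p(N^0)=c_p(N^0)\ge0$ for these $p$.
\end{proof}

\begin{remark}\label{lower}
The constants \eqref{constants} increase with $k$. So, with the same $w$ and $c$, part (1) also holds with $k$ replaced by any smaller degree. Note also that the left side of (1) is an upper bound for the value of $\lambda$ on the kernel of $H^k(G_n;M)\to H^k(G_a;M)$.
\end{remark}

\section{Stability with arbitrary coefficients}\label{stability}

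In this section, $k$ is fixed and $c$ and $w$ are as in \eqref{constants}. We write $x\ll y$ if $x\le Cy$ for a constant $C$ which depends only on $k$ and $\G$. In particular, $C$ does not depend on $n$, on the module, or on the field.

We will use the finiteness hypothesis as follows. For $i\geq n_0$, choose a resolution of $\Z$ by finitely generated free $\Z G_i$-modules. If $S$ is a $(G_i\times O)$-module, then $H^q(G_i;S)$ is a subquotient of $S^{\oplus R}$ as an $O$-module, where $R$ depends only on $i$ and $q$. When $i$ and $q$ are bounded in terms of $k$ and $\G$, this gives
\begin{equation}\label{cells}
\lambda\big(H^q(G_i;S)\big)\ll\lambda(S).
\end{equation}

\subsection{Bounded variation}

\begin{proof}[Proof of Theorem \ref{variation}]
Take $O$ trivial and $\lambda=\dim$, and let $q\le k$. Proposition \ref{key} with $a=w$, together with \eqref{cells}, gives $\sum_{w<i\le n}t^q(i)\ll\dim M$. On the other hand,
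\begin{equation}\label{euler}
\sum_{a<i\le a'}\big(e^q(i)-t^q(i)\big)=\dim H^q(G_a;M)-\dim H^q(G_{a'};M)
\end{equation}
for all $w\le a\le a'\le n$. Taking $a=w$ and $a'=n$, we find that $\sum_{w<i\le n}e^q(i)\ll\dim M$ as well. The theorem follows, because $H^q(G_i,G_{i-1};M)$ has dimension $t^q(i)+e^{q-1}(i)$, where $e^{-1}(i)=0$.
\end{proof}

Write
\[r_i(M)=\bigoplus_{q\le k}H^q(G_i,G_{i-1};M).\]

\begin{corollary}\label{untwisted}
For every field $\F$, the following hold.
\begin{enumerate}
\item We have $\dim H^q(G_n;\F)\ll1$ for $q\le k$ and $n\ge w$.
\item There is an integer $b$ with $w+c\le b\ll1$ such that $r_i(\F)=0$ for $b-c<i\le b$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Theorem \ref{variation} and \eqref{cells}. By Theorem \ref{variation}, there are at most $B$ integers $i>w$ with $r_i(\F)\ne0$. So one of the $B+1$ intervals $(w+(l-1)c,\,w+lc]$, with $1\le l\le B+1$, contains none of them.
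\end{proof}

\subsection{The optimal estimate}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $k$. The case $k=0$ is trivial, so let $k\ge1$. The group $G_n$ is perfect, so $M/M^{G_n}$ has no nonzero invariants. In view of the long exact sequence of $0\to M^{G_n}\to M\to M/M^{G_n}\to0$ and the theorem in degree $k-1$, it suffices to prove that
\[\dim H^k(G_n;M)\ll\tau/n\qquad\text{when }M^{G_n}=0.\]
Here $\tau=\tau_m(M)$ and $m=\lceil n/5^k\rceil$. We assume throughout that $n$ is large in terms of $k$ and $\G$.

Let $b$ be as in Corollary \ref{untwisted}. We will choose an integer $a$ with $n/4<a\le n/2$ and consider the restriction maps
\[H^k(G_n;M)\xrightarrow{\ \alpha\ }H^k(G_a;M)\xrightarrow{\ \beta\ }H^k(G_b;M).\]
We bound in turn the kernel of $\alpha$, the kernel of $\beta$ on the image of $\alpha$, and the image of $\beta\alpha$.

\smallskip
\noindent\emph{Step 1: The kernel of $\alpha$.}
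In this step $\lambda=\dim$. Let $q<k$ and $n/5\le i\le n$. Then $\lceil i/5^q\rceil\ge m$ and $\dim M^{G_i}\le\tau$. The induction hypothesis and Corollary \ref{untwisted}(1) therefore give
\[\dim H^q(G_i;M)\ll\tau.\]
In particular, $e^q(i)\ll\tau$ whenever $q<k$ and $i>\lfloor n/4\rfloor-c$. By Proposition \ref{key} and Remark \ref{lower}, we get $\sum_{n/4<i\le n}t^q(i)\ll\tau$ for $q<k$. Now \eqref{euler} shows that
\[\sum_{q<k}\ \sum_{n/4<i\le n/2}e^q(i)\ll\tau .\]
The interval $(n/4,n/2]$ contains at least $n/(5c)$ disjoint runs of $c$ consecutive integers. Hence we can choose $a\in(n/4,n/2]$ such that $e^q(i)\ll\tau/n$ for all $q<k$ and $a-c<i\le a$. For this choice, Proposition \ref{key} gives
\[\dim\ker\alpha\ll\tau/n.\]

\smallskip
\noindent\emph{Step 2: The kernel of $\beta$ on the image of $\alpha$.}
Let $O=G_{[1,n-a]}$, which commutes with $G_a$. Inner automorphisms act trivially on $H^k(G_n;M)$, so $O$ acts trivially on the image of $\alpha$. Thus
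\[\dim(\operatorname{im}\alpha\cap\ker\beta)\le\tau_O(\ker\beta).\]
Apply Proposition \ref{key} to the $(G_a\times O)$-module $M$, with $\lambda=\tau_O$ and with $(a,b)$ in place of $(n,a)$. The cokernel of $H^q(G_i;M)\to H^q(G_{i-1};M)$ embeds in $r_i(M)$ for $q<k$. So we obtain
\[\tau_O(\ker\beta)\ll\max_{b-c<i\le b}\tau_O\big(r_i(M)\big)\le\max_{b-c<i\le b}\ \sum_S\tau_O\big(r_i(S)\big),\]
where $S$ runs over the composition factors of $M$ as a module over $O\times G_b$. There are three kinds of factors.
\begin{itemize}
\item If $O$ acts nontrivially on $S$, then $S$ is a sum of copies of one nontrivial irreducible $O$-module. So $\tau_O(S)=0$, and $S$ contributes nothing by \eqref{cells}.
\item If $S$ is trivial, then it contributes nothing by the choice of $b$.
\item If $O$ acts trivially on $S$ and $G_b$ does not, then the contribution of $S$ is $\ll\dim S$ by \eqref{cells}.
\end{itemize}
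Let $\mu$ be the sum of the dimensions of the factors of the third kind. We have $n-a\ge n/2$ and $m\le\lceil n/5\rceil$. So Lemma \ref{counting} gives $\mu\ll\tau/n$, and therefore
\[\dim(\operatorname{im}\alpha\cap\ker\beta)\ll\tau/n.\]

\smallskip
\noindent\emph{Step 3: The image of $\beta\alpha$.}
Let $O'=G_{[1,n-b]}$. As before, $O'$ acts trivially on the image of $\beta\alpha$. Take a composition series of $M$ over $O'\times G_b$. Since $O\subseteq O'$, its factors of the third kind have total dimension at most $\mu$. It has at most $\tau_{O'}(M)$ trivial factors. Arguing as in Step 2, we get
\begin{equation}\label{image}
\dim\operatorname{im}\beta\alpha\le\tau_{O'}\big(H^k(G_b;M)\big)\ll\mu+\dim H^k(G_b;\F)\cdot\tau_{O'}(M).
\end{equation}
If $k=1$, the last term vanishes because $G_b$ is perfect, and the proof is complete.

Suppose that $k\ge2$. It remains to show that $\tau_{O'}(M)\ll\tau/n$, for which we use Lemma \ref{trivial}. Let $V$ be a nontrivial composition factor of $M$ over $O'\cong G_{n-b}$. We have $\lceil(n-b)/5\rceil\ge m$, so the theorem in degree $1$ gives $\dim H^1(O';V)\ll\tau_m(V)/n$. Summing over $V$, we find that
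\[\sum_V\dim H^1(O';V)\ll\tau/n.\]

Finally we bound $M^{O'}$. Take $\lambda=\dim$ again, so that $e^0(i)=\dim M^{G_{i-1}}-\dim M^{G_i}$. By Proposition \ref{key}(2), $e^0(i)$ is nonincreasing for $m\le i\le n$. Hence
\[(n-b-m)\,e^0(n-b)\le\sum_{m<i\le n-b}e^0(i)\le\dim M^{G_m}\le\tau.\]
The subgroup $O'$ is conjugate to $G_{n-b}$ by Lemma \ref{blocks}, and $M^{G_n}=0$. Therefore
\[\dim M^{O'}=\sum_{n-b<i\le n}e^0(i)\le b\,e^0(n-b)\ll\tau/n.\]
Lemma \ref{trivial} now gives $\tau_{O'}(M)\ll\tau/n$. By \eqref{image}, we conclude that $\dim\operatorname{im}\beta\alpha\ll\tau/n$.
\end{proof}

When $\Gamma_n$ is not perfect, the role of the invariants is played by the largest submodule on which $\Gamma_n$ acts through its abelianization.

\begin{corollary}\label{gamma}
Let $\G$ be admissible and let $k\ge0$. There is a constant $C$ such that for all large $n$ and every $\Gamma_n$-module $M$, the kernel and cokernel of
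\[H^k(\Gamma_n;M^{G_n})\longrightarrow H^k(\Gamma_n;M)\]
have dimension at most $C\tau_m(M)/n$, where $m=\lceil n/5^k\rceil$. In particular, if $M$ is absolutely irreducible and $\dim M>1$, then $\dim H^k(\Gamma_n;M)\le C\dim M/n$.
\end{corollary}

\begin{proof}
Let $M'=M/M^{G_n}$. It has no nonzero $G_n$-invariants, so Theorem \ref{main} gives $\dim H^q(G_n;M')\ll\tau_m(M)/n$ for $q\le k$. The group $\Gamma_n^{\ab}$ is finitely generated abelian and independent of $n$. The Hochschild--Serre spectral sequence therefore gives the same estimate for $H^q(\Gamma_n;M')$, and the first claim follows. If $M$ is absolutely irreducible and $M^{G_n}\neq0$, then $M=M^{G_n}$ is one dimensional.
\end{proof}

\section{Applications}\label{applications}

\subsection{Moduli spaces of curves}

Let $\Mod_g$ and $\Mod_g^1$ be the mapping class groups of a closed and of a once punctured surface of genus $g$. Local systems on $\cM_g$ are the same as $\Mod_g$-modules.

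\begin{proof}[Proof of Theorem \ref{moduli}]
The group $\Mod_g$ is perfect for $g\geq3$, and $u$ is additive in short exact sequences. As in the proof of Theorem \ref{main}, it suffices to show that $\dim H^k(\Mod_g;V)\ll u(V)/g$ when $V$ has no nonzero invariants.

Pull $V$ back along the surjection $\Mod_{g,1}\to\Mod_g$. For $m\ge3$, the subgroup $G_m=\Mod_{m,1}$ contains a Dehn twist about a nonseparating curve, so $\tau_m(V)\le u(V)$. By Theorem \ref{main},
\[\dim H^q(\Mod_{g,1};V)\ll u(V)/g\qquad\text{for }q\le k.\]
The group $\Mod_{g,1}$ is a central extension of $\Mod_g^1$ by $\Z$. The Gysin sequence
\[H^{q-2}(\Mod_g^1;V)\longrightarrow H^q(\Mod_g^1;V)\longrightarrow H^q(\Mod_{g,1};V)\]
gives the same estimate for $H^q(\Mod_g^1;V)$, by induction on $q$.

Let $\pi\colon B\Mod_g^1\to B\Mod_g$ be the universal surface bundle, and let $e$ be its vertical Euler class. Then $\pi_!(e\cup\pi^*x)=(2-2g)x$ for all $x\in H^k(\Mod_g;V)$. Since $2g-2\ne0$ in $\F$, the map $\pi^*$ is injective.
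\end{proof}

\subsection{Finite index subgroups}

\begin{proof}[Proof of Theorem \ref{covers}]
Let $M=\Map(G_n/H,\F)$. Then $\dim M=[G_n:H]$ and $M^{G_n}=\F$. Under Shapiro's lemma, the map in Theorem \ref{main} becomes the restriction map $H^k(G_n;\F)\to H^k(H;\F)$. This proves the first claim.

The abelian group $H_k(H;\Z)$ is finitely generated. Its minimal number of generators is $\max_p\dim (H_k(H;\Z)\otimes\F_p)$, which is at most $\max_p\dim H^k(H;\F_p)$. The constants in Theorem \ref{main} and Corollary \ref{untwisted} do not depend on the field, so the second claim follows from the first.
\end{proof}

\subsection{Character varieties}

\begin{proof}[Proof of Theorem \ref{characters}]
At an irreducible representation $V$, the dimension of the character variety is at most $\dim H^1(\Gamma_n;\End V)$; see Lubotzky--Magid \cite{LM}. Consider the exact sequence
\[0\longrightarrow H^1\big(\Gamma_n^{\ab};(\End V)^{G_n}\big)\longrightarrow H^1(\Gamma_n;\End V)\longrightarrow H^1(G_n;\End V).\]
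Since $G_n$ is perfect, Theorem \ref{main} bounds the dimension of the last term by $Cd^2/n$. The group $\Gamma_n^{\ab}$ is cyclic, and for a cyclic group $\dim H^1\le\dim H^0$ with any finite dimensional coefficients. So the first term has dimension at most $\dim(\End V)^{\Gamma_n}$, which equals $1$ by Schur's lemma.
\end{proof}

\end{document}
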